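\documentclass[12pt]{amsart}
\usepackage[top=1.5in, bottom=1.5in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}

\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=magenta}

\begin{document}
\title[Divergence in $L^1$ Beyond Polynomial Growth]{Failure of the $L^1$ Pointwise Ergodic Theorem Beyond Polynomial Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a_n$ enumerate a random set which contains each natural number $k$ independently, with non-increasing probability $\sigma_k$. We prove that if $a_n$ is not polynomially bounded then, almost surely, every aperiodic measure-preserving system carries an $f\in L^1$ for which the averages
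\[ \frac1N\sum_{n=1}^N T^{a_n}f \]
are unbounded almost everywhere. The same holds for $a_n=\lfloor a(n)\rfloor$ whenever $a$ is a Hardy field function of superpolynomial growth, which answers a question of Daskalakis, Mirek and Wierdl in the negative. It also holds for every sequence with $\frac{n}{\log n}(\frac{a_{n+1}}{a_n}-1)\to\infty$. For a wide range of random sequences we find the optimal Orlicz class for convergence: it is $L\log L$ when $\sigma_k=(\log k)^\beta/k$, $\beta>0$, and $L\log\log L$ when $\sigma_k=\exp((\log k)^\theta)/k$, $0<\theta<1$.
\end{abstract}

\maketitle

\section{Introduction}
Let $\{a_n\}$ be a sequence of natural numbers, and let $(X,\mu,T)$ be a \emph{measure-preserving system}, by which we mean a standard probability space with an invertible measure-preserving transformation. Writing $T^nf=f\circ T^n$, one would like to know for which $f$ the averages
\begin{equation}\label{avg}
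A_Nf:=\frac1N\sum_{n\le N}T^{a_n}f
\end{equation}
converge $\mu$-a.e. The sequence is \emph{universally $L^p$-good} if they do so for every $f\in L^p(X)$ in every system. Birkhoff's theorem says that $a_n=n$ is universally $L^1$-good. We ask how fast a regularly growing sequence with this property can grow.

The basic test case is the random model of Bourgain \cite{B0}. Let $\{X_n\}$ be independent $\{0,1\}$ valued random variables whose expectations $\sigma_n$ are non-increasing and satisfy
\[ W_N:=\sigma_1+\dots+\sigma_N\to\infty. \]
The \emph{random sequence} $\{a_n(\omega)\}$ lists the set $\{k:X_k(\omega)=1\}$ in increasing order. Formulas for $\sigma_n$ are always meant for large $n$. For $p>1$, even nearly exponential growth is allowed.

\begin{theorem}[{\cite[Proposition 8.2]{B0}}]
Let $1<p\le2$ and $B>\frac1{p-1}$. If $\sigma_n=(\log\log n)^B/n$, then the random sequence is almost surely universally $L^p$-good.
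\end{theorem}

At $p=1$, LaVictoire \cite{LV} proved convergence for $\sigma_n=n^{-\alpha}$, $0<\alpha<1/2$. Krause and Zorin-Kranich \cite{KZ} obtained a version of his theorem which is uniform over large classes of weights, and Burstein, Catani and Krause \cite{BCK} recently reached $\alpha=1/2$. Divergence was known for $\sigma_n$ extremely close to $1/n$, where it already occurs for bounded functions \cite{JLW,MRW}.

Among deterministic sequences, Buczolich \cite{Bu} found a universally $L^1$-good one whose gaps tend to infinity. The sequence $\lfloor n^c\rfloor$ is universally $L^1$-good for $1<c<7/6$ \cite{UZ,M,KS}, and Christ \cite{Ch} constructed such sequences with $a_n\approx n^k$ for every integer $k\geq 1$. On the other hand, the $L^1$ theorem fails for the squares \cite{BM}, and for higher powers and the primes \cite{LV2}, because of their distribution in residue classes. Beyond polynomial growth, Daskalakis, Mirek and Wierdl \cite{DMW} showed that $\lfloor\exp((\log n)^c)\rfloor$, $1<c<8/7$, is universally $L^p$-good for every $p>1$. They asked whether the weak type $(1,1)$ maximal inequality, and with it the $L^1$ theorem, holds for these sequences.

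We show that, for random and for Hardy field sequences alike, the $L^1$ theorem requires polynomial growth. It fails in the following strong sense.

\begin{definition}
A sequence $\{a_n\}$ is \emph{universally $L^1$-bad} if in every aperiodic system there is a non-negative $f\in L^1(X)$ with $\limsup_N A_Nf=\infty$ $\mu$-a.e.
\end{definition}

Recall that a \emph{Hardy field} is a field of germs at $+\infty$ of real functions which is closed under differentiation. The logarithmico-exponential functions form one.

\begin{theorem}\label{Main}
The following sequences are universally $L^1$-bad:
\begin{itemize}
\item[(a)] almost surely, the random sequence, whenever
\[ \liminf_{N\to\infty}\frac{\log W_N}{\log N}=0; \]
\item[(b)] every sequence of natural numbers such that
\[ \frac n{\log n}\Big(\frac{a_{n+1}}{a_n}-1\Big)\to\infty; \]
\item[(c)] $a_n=\lfloor a(n)\rfloor$, for every positive Hardy field function $a$ such that
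\[ \frac{\log a(x)}{\log x}\to\infty. \]
\end{itemize}
In each case the maximal operator $\sup_N|A_Nf|$ for the shift on $\Z$ is not even of restricted weak type $(1,1)$.
\end{theorem}

\begin{remark}
The hypothesis in (a) says precisely that $a_n(\omega)$ is almost surely not bounded by a polynomial. Part (c) covers $\lfloor\exp((\log n)^c)\rfloor$ for all $c>1$, as well as $\lfloor n^{\log\log n}\rfloor$. Some regularity is needed, since the universally $L^1$-good block sequences of Bellow and Losert \cite{BL} can outgrow any prescribed function.
\end{remark}

Part (b) should be compared with the theorem of Jones and Wierdl \cite[Corollary 2.14]{JW}, which gives divergence in $L^1$ when $a_{n+1}/a_n\ge1+(\log n)^{-1+\eta}$ for some $\eta>0$. Their condition forces growth faster than $\exp(n/\log n)$, while ours begins just beyond $\exp((\log n)^2)$.

For random sequences we can also say what replaces $L^1$. Set
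\[ u(t):=\min\{N\ge1:W_N\ge t\},\qquad \Lambda(t):=\log\log(u(t)+20). \]
Thus $u(n)$ is the deterministic counterpart of $a_n(\omega)$.

\begin{theorem}\label{Orlicz}
Suppose that, for some $\epsilon,C>0$ and all large $t$,
\[ (1+\epsilon)\log\log t\le\Lambda(t)\le(1-\epsilon)\log t,\qquad \Lambda(t^2)\le C\Lambda(t). \]
Then almost surely the random sequence has the following two properties.
\begin{itemize}
\item[(i)] In every system, if $\int|f|\,\Lambda(|f|)\,d\mu<\infty$, then $A_Nf$ converges $\mu$-a.e.\ to the conditional expectation of $f$ on the invariant factor.
\item[(ii)] If $\Psi\ge0$ is non-decreasing and $\Psi(t)=o(t\Lambda(t))$, then in every aperiodic system there is a non-negative $f\in L^1(X)$ with $\int\Psi(f)\,d\mu<\infty$ and $\limsup_NA_Nf=\infty$ $\mu$-a.e.
\end{itemize}
\end{theorem}

The optimal class is therefore $L\log L$ for $\sigma_n=(\log n)^\beta/n$, $\beta>0$, and $L\log\log L$ for $\sigma_n=\exp((\log n)^\theta)/n$, $0<\theta<1$. The proof of (i) is a standard truncation argument. The new part is (ii).

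The obstruction behind these results is additive independence. Take a set of sums of terms of the sequence, using about $2^j$ terms from the $j$th of $L$ consecutive dyadic blocks of indices. A sum with one additional term from the $j$th block can be returned to this set in $2^j$ ways, by removing any one of its terms from that block. This multiplicity compensates for the length of the block, so all $L$ averages reach the same height. If the sums are mostly distinct, they reach it in different places, and the weak type constant is at least $L/8$. Sums of $m$ terms can be mostly distinct only if $a_n$ grows at least like $n^m$, which is why superpolynomial growth enters. For $\sigma_n=n^{-\alpha}$ the construction shows only that the weak type constant is at least of order $\log\frac1{1-\alpha}$. We do not settle the range $1/2<\alpha<1$.

Distinctness of the sums is easy to check in cases (a) and (b). In case (c) it is a Diophantine problem, which we solve with the determinant method of Bombieri and Pila \cite{BP}, in the form given to it by Pila and Wilkie \cite{PW}. This method has been used for equal sums of powers, for instance by Salberger and Wooley \cite{SW}, and for rational points near definable sets by Habegger \cite{H}. To treat an arbitrary Hardy field function, we combine it with a zero estimate that needs only approximate knowledge of finitely many derivatives.\\

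The paper is organized as follows:\\
In \S\ref{sec:prelim} we fix notation and recall some standard results;\\
In \S\ref{sec:key} we show that distinct sums lead to divergence;\\
In \S\ref{sec:random} we treat random sequences;\\
In \S\ref{sec:zero} we prove the zero estimate;\\
In \S\ref{sec:det} we treat deterministic sequences and finish the proof of Theorem \ref{Main}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and Tools}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. Constants may depend on parameters that have been declared fixed, and other dependence is shown by subscripts. The \emph{oscillation} of a real function on a set is its supremum minus its infimum.

Let $S_N:=X_1+\dots+X_N$. By the strong law of large numbers, $S_N/W_N\to1$ almost surely. Since $t\le W_{u(t)}\le t+1$, it follows that almost surely
\begin{equation}\label{location}
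u(n/2)<a_n(\omega)\le u(2n)\quad\text{for all large }n.
\end{equation}
We will use Bernstein's inequality (see \cite{TV}): if $Z_n$ are independent complex random variables with mean zero, $|Z_n|\le1$ and $\sum\EE|Z_n|^2\le V$, then
\[ \mathbb P\Big(\Big|\sum Z_n\Big|\ge y\Big)\le4\exp\big(-c\min\{y^2/V,y\}\big) \]
for an absolute constant $c>0$.

\subsection{Semialgebraic Sets}
This material is needed only in \S\ref{sec:det}. A set in $\R^e$ has \emph{complexity} at most $q$ if it is defined by a Boolean combination of sign conditions on at most $q$ real polynomials of degree at most $q$. There is no restriction on the coefficients. The complexity of a function is that of its graph. We use the following facts \cite{BCR}, in which ``bounded'' means bounded in terms of $q$ and the ambient dimension.

Projections and boundaries of such sets have bounded complexity, and the boundary of a semialgebraic subset of $\R^e$ has dimension less than $e$. Each such set is a union of boundedly many cylindrical \emph{cells} of bounded complexity. A cell of dimension $d$ has $d$ \emph{free} coordinates, and projection onto them maps it homeomorphically onto an open subset of $\R^d$. The first coordinate is either free or constant on the cell.

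A semialgebraic function of one variable satisfies a non-trivial polynomial equation of bounded degree. For any $l$, its domain splits into $O_{q,l}(1)$ points and open intervals, such that on each interval the function is real analytic and each of its first $l$ derivatives is positive, negative or identically zero.

\begin{proposition}[Yomdin--Gromov; see \cite{G,PW}]\label{YG}
Let $Y\subset[0,1]^e$ be compact, of complexity at most $q$ and of dimension at most $d$, and let $b\ge1$. Then $Y$ is covered by the images of $O_{e,q,b}(1)$ maps $(0,1)^d\to[0,1]^e$ of class $C^b$, all of whose partial derivatives of order at most $b$ are bounded by $1$.
\end{proposition}

We also need Jarn\'ik's theorem \cite{J}: a strictly convex arc in $[0,R]^2$ contains $O(R^{2/3})$ integer points.

\section{A Key Proposition}\label{sec:key}
In this section $\{a_n\}$ is any sequence of integers. For a finite set $U$ of indices put
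\[ s(U):=\sum_{n\in U}a_n. \]
Given integers $L\ge1$ and $r\ge2$, consider the blocks of indices
\[ I_j:=(2^jr,2^{j+1}r]\cap\Z,\qquad 1\le j\le L. \]
Let $\mathcal F_0$ be the family of subsets of $I_1\cup\dots\cup I_L$ having exactly $2^j-1$ elements in $I_j$ for every $j$. Let $\mathcal F_j$ consist of the sets obtained from members of $\mathcal F_0$ by adding one new element of $I_j$. The families $\mathcal F_1,\dots,\mathcal F_L$ are disjoint, and we denote their union by $\mathcal F$. All members of $\mathcal F$ have the same cardinality, namely $2^{L+1}-L-1$.

We call the pair $(L,r)$ \emph{admissible} if $s$ takes at least $|\mathcal F|/2$ different values on $\mathcal F$.

\begin{proposition}\label{KEY}
Let $\Psi:[0,\infty)\to[0,\infty)$ be non-decreasing. Suppose that there is a sequence of admissible pairs along which $L\to\infty$ and $\Psi(Cr)=o(Lr)$ for each fixed $C$. Then the maximal operator on $\Z$ is not of restricted weak type $(1,1)$, and in every aperiodic system there is an $f\ge0$ with
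\[ \int\big(f+\Psi(f)\big)\,d\mu<\infty,\qquad \limsup_NA_Nf=\infty\quad\mu\text{-a.e.} \]
\end{proposition}

\begin{proof}
For an admissible pair, set $E:=-s(\mathcal F_0)$ and $E^*:=-s(\mathcal F)$. We have
\[ \frac{|\mathcal F_j|}{|\mathcal F_0|}=\binom{2^jr}{2^j}\Big/\binom{2^jr}{2^j-1}=\frac{2^jr-2^j+1}{2^j}\ge\frac r2, \]
and therefore
\begin{equation}\label{size}
|E^*|\ge\tfrac14Lr\,|E|.
\end{equation}
If $x=-s(U)$ with $U\in\mathcal F_j$, then $x+a_n=-s(U\setminus\{n\})$ lies in $E$ for each of the $2^j$ indices $n\in U\cap I_j$. Taking $N=2^{j+1}r$, we find that
\begin{equation}\label{height}
\sup_N\frac1N\sum_{n\le N}\one_E(x+a_n)\ge\frac1{2r}\qquad\text{for all }x\in E^*.
\end{equation}
By \eqref{size} and \eqref{height}, the restricted weak type constant is at least $L/8$.

We pass to an aperiodic system in the usual way, following Sawyer \cite{Saw} and Conze \cite{Co}. Fix an integer $i\ge1$. For large $H$, Rokhlin's lemma gives disjoint sets $B,TB,\dots,T^{H-1}B$ of total measure at least $1-1/H$. Let $G$ consist of $\lceil iH/|E^*|\rceil$ points drawn independently and uniformly from $\{0,\dots,H-1\}$. An integer $h$ with $h-E^*\subset[0,H)$ lies outside $G+E^*$ with probability at most $e^{-i}$. Hence, for large $H$ and some choice of $G$, the set $Y:=\bigcup_{g\in G}T^gB$ satisfies
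\[ \mu(Y)\le\frac{2i}{|E^*|},\qquad \mu\Big(\bigcup_{x\in E^*}T^xY\Big)\ge1-2e^{-i}. \]
Put $E_i:=\bigcup_{x\in E}T^xY$. By \eqref{size} and \eqref{height},
\[ \mu(E_i)\le\frac{8i}{Lr},\qquad \mu\Big(\sup_NA_N\one_{E_i}\ge\frac1{2r}\Big)\ge1-2e^{-i}. \]

By hypothesis, we may choose the pair $(L_i,r_i)$ used to build $E_i$ so that
\[ \big(2ir_i+\Psi(2ir_i)\big)\,\mu(E_i)\le2^{-i}. \]
Let $f:=\sup_i2ir_i\one_{E_i}$. Almost every point lies in only finitely many $E_i$, so $\int(f+\Psi(f))\,d\mu\le\Psi(0)+1$. For every $i$ we have $\sup_NA_Nf\ge i$ on a set of measure at least $1-2e^{-i}$. Thus $\sup_NA_Nf=\infty$ a.e. Each $A_Nf$ is finite a.e., so the upper limit is infinite as well.
\end{proof}

\begin{corollary}\label{criterion}
Suppose that for each fixed $m$ the sums $s(U)$, where $U\subset\{1,\dots,R\}$ and $|U|=m$, take $(1-o(1))\binom Rm$ different values as $R\to\infty$. Then $\{a_n\}$ is universally $L^1$-bad, and the restricted weak type $(1,1)$ inequality fails on $\Z$.
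\end{corollary}

\begin{proof}
Fix $L$, and take $m=2^{L+1}-L-1$ and $R=2^{L+1}r$. The map $s$ becomes injective on the $m$-element subsets of $\{1,\dots,R\}$ once $o(R^m)$ of them are discarded, while $|\mathcal F|\gtrsim_LR^m$. So $(L,r)$ is admissible for all large $r$. Apply Proposition \ref{KEY} with $\Psi(t)=t$.
\end{proof}

\section{The Proof of Theorem \ref{Main}(a) and of Theorem \ref{Orlicz}}\label{sec:random}
Let $r$ run over the powers of two, put $d(r):=\log u(r)/\log r$, and let $L(r)$ be the largest integer with
\[ 2^{L(r)+1}\le\min\{d(r)/6,\ r/4\}. \]

\begin{lemma}\label{random}
Almost surely, $(L(r),r)$ is admissible for every sufficiently large power of two $r$ with $L(r)\ge1$.
\end{lemma}

\begin{proof}
Write $M=2^{L(r)+1}$. By \eqref{location}, for large $r$ the terms $a_n$ with $2r<n\le Mr$ lie in $J:=(u(r),u(2Mr)]$. Since $\sigma_n$ is non-increasing,
\[ \sum_{n\in J}\sigma_n\le2Mr+1\le r^2,\qquad \max_{n\in J}\sigma_n\le\frac{W_{u(r)}}{u(r)}\le\frac{r^2}{u(r)}. \]
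If $s$ is not injective on $\mathcal F$, then after cancelling common terms we obtain a relation
\[ n_1+\dots+n_k=n_{k+1}+\dots+n_{2k},\qquad 1\le k\le M, \]
among distinct elements of $J$ with $X_{n_1}=\dots=X_{n_{2k}}=1$. The last variable is determined by the others. So the expected number of such relations is at most
\[ \sum_{k\le M}\frac{r^{4k}}{u(r)}\le2r^{4M-d(r)}\le2r^{-2}. \]
The Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(a)]
If $r$ is the power of two in $(W_N,2W_N]$, then $u(r)>N$, and so $d(r)\ge\log N/\log(2W_N)$. By hypothesis, $L(r)$ is therefore unbounded. Apply Lemma \ref{random} and Proposition \ref{KEY} with $\Psi(t)=t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Orlicz}]
For large $r$ the hypotheses give $d(r)\le r$ and
\[ \log d(r)=\Lambda(r)-\log\log r+o(1)\gtrsim\Lambda(r). \]
Thus $L(r)\gtrsim\Lambda(r)$. For fixed $C'\geq 1$ and large $r$ we also have $\Lambda(C'r)\lesssim\Lambda(r)$, so $\Psi(C'r)=o(rL(r))$. Part (ii) now follows from Lemma \ref{random} and Proposition \ref{KEY}.

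For (i) we split $f$ according to its height, as in \cite{Ch,BCK}. We may assume that $f\ge0$. Fix a rational $\rho>1$, and for large $j$ set
\[ t_j:=\rho^j,\qquad N_j:=u(t_j),\qquad h_j:=t_je^{-\Lambda(t_j)}\ge t_j^\epsilon, \]
\[ B_j:=\frac1{W_{N_j}}\sum_{n\le N_j}X_nT^n,\qquad \overline B_j:=\frac1{W_{N_j}}\sum_{n\le N_j}\sigma_nT^n. \]
Note that $\log N_j\le W_{N_j}$. Applying Bernstein's inequality at $N_j^3$ equally spaced frequencies, and then the Borel--Cantelli lemma, we obtain almost surely
\[ \sup_{\xi\in\R}\Big|\sum_{n\le N_j}(X_n-\sigma_n)e^{2\pi in\xi}\Big|^2\lesssim W_{N_j}\log N_j \]
for large $j$. Hence, in every system,
\begin{equation}\label{norms}
\|B_j-\overline B_j\|_{L^2\to L^2}^2\lesssim_\omega h_j^{-1},\qquad \|B_j-\overline B_j\|_{L^1\to L^1}\lesssim_\omega1.
\end{equation}
Write $f=f_j'+f_j''+f_j'''$, where the three terms are the restrictions of $f$ to $\{f\le h_j\}$, $\{h_j<f\le t_j\}$ and $\{f>t_j\}$. By \eqref{norms},
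\begin{multline*}
\sum_j\Big(\|(B_j-\overline B_j)f_j'\|_2^2+\|(B_j-\overline B_j)f_j''\|_1\Big)\\
\lesssim_\omega\int f\sum_{j:\,t_j\ge f}\min\{1,f/h_j\}\,d\mu.
\end{multline*}
At a point where $f=y$, the inner sum is $O(\Lambda(y))$. Indeed, when $y\le t_j\le y^{2/\epsilon}$ we have $\Lambda(t_j)\lesssim\Lambda(y)$, so these terms are at most $\min\{1,e^{O(\Lambda(y))}y/t_j\}$. The remaining terms are at most $t_j^{-\epsilon/2}$. The integral is therefore finite, and $(B_j-\overline B_j)(f_j'+f_j'')\to0$ a.e.

Next,
\[ \sum_j\mu(B_jf_j'''\ne0)\le\sum_jS_{N_j}\,\mu(f>t_j)\lesssim_\omega\|f\|_1, \]
so $B_jf_j'''\to0$ a.e. Let $\mathcal I$ denote the invariant factor. Since $\sigma_n$ is non-increasing, Birkhoff's theorem and summation by parts give $\overline B_jg\to\EE(g|\mathcal I)$ a.e.\ for all $g\in L^1$. Taking $g=f\one_{\{f>y\}}$ and letting $y\to\infty$ shows that $\overline B_jf_j'''\to0$ a.e. Altogether, $B_jf\to\EE(f|\mathcal I)$ a.e.

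It follows that $A_Nf$ has this limit along $N=S_{N_j}$. The ratios of consecutive such $N$ tend to $\rho$. As $f\ge0$, the upper and lower limits of the full sequence $A_Nf$ are within a factor $\rho$ of $\EE(f|\mathcal I)$. Now let $\rho\downarrow1$.
\end{proof}

\section{A Zero Estimate}\label{sec:zero}
At a suitable scale, a Hardy field function of superpolynomial growth resembles $e^z$. We need to know that a sum of such functions, of very different sizes, cannot be nearly constant along an algebraic curve. For exact exponentials, non-constancy is a case of Borel's classical theorem on their linear independence. The following version is stable under perturbation. The \emph{degree} of a meromorphic function is its number of poles, counted with multiplicity.

\begin{proposition}\label{zero}
For all $m,\Delta\ge1$ there are an integer $l\ge1$ and an $\eta>0$ with the following property. Suppose that
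\begin{itemize}
\item $\Sigma$ is a compact connected Riemann surface of genus at most $\Delta$, and $p\in\Sigma$;
\item $z_1,\dots,z_m$ are meromorphic functions on $\Sigma$ of degree at most $\Delta$, which vanish at $p$ and are not all identically zero;
\item $g_1,\dots,g_m$ are polynomials with $|g_i^{(k)}(0)-1|\le\eta$ for $1\le k\le l$;
\item $c_1,\dots,c_m$ are positive numbers with $c_i\le\eta c_{i+1}$.
\end{itemize}
Then $\sum_ic_i\big(g_i(z_i)-g_i(0)\big)$ vanishes at $p$ to order at most $l$.
\end{proposition}

Call a holomorphic function \emph{$v$-valent} on a set if it takes no value there more than $v$ times, counted with multiplicity. We will use the following consequence of Montel's theorem.

\begin{lemma}\label{montel}
Let $h_\nu$ be holomorphic on a plane domain and uniformly bounded on some disc in it. Suppose that on each compact subset, for large $\nu$, the function $h_\nu$ is constant or $v$-valent, where $v$ is fixed. Then a subsequence converges locally uniformly on the domain.
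\end{lemma}

\begin{proof}
We may assume that no $h_\nu$ is constant. Along a subsequence, the points where $h_\nu\in\{0,1\}$ accumulate in the domain only on a finite set. Off that set the family is normal by Montel's theorem, and the limit $\infty$ is excluded by the bound on the disc. The maximum principle extends the convergence across the finite set.
\end{proof}

In the next lemma all the data depend on an index $\nu\to\infty$, which we suppress.

\begin{lemma}\label{valency}
Fix $m,\Delta\geq 1$ and $\rho>0$. Let $z_1,\dots,z_m$ be non-constant meromorphic functions of degree at most $\Delta$ on a compact connected Riemann surface $\Sigma$ of genus at most $\Delta$. Let $g_1,\dots,g_m$ be entire functions tending to $e^z$ locally uniformly, and let $c_i>0$ satisfy $c_i/c_{i+1}\to0$. Then there is a $v$ such that, for all large $\nu$, the function $F:=\sum_ic_ig_i(z_i)$ is $v$-valent on
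\[ G(\rho):=\{p\in\Sigma:\max_i|z_i(p)|<\rho\}. \]
\end{lemma}

\begin{proof}
We use induction on $m$, the argument below covering $m=1$ as well. If the lemma fails, then along a subsequence there are numbers $b=b_\nu$ for which the number of zeros of $F-b$ in $G(\rho)$ tends to infinity. We will contradict this with the argument principle, passing to further subsequences freely.

\emph{Step 1: charts.} For each $k$, consider the critical values of $z_k$, together with the values of $z_k$ at the points where some $z_i$ equals $0$, $1$ or $\infty$. By the Riemann--Hurwitz formula there are boundedly many of these values. We may assume that they converge in the Riemann sphere. Let $P\subset\C$ be the finite set of all their finite limits, for all $k$.

Let $Q$ be a disc or rectangle whose closure misses $P$. For large $\nu$, every branch of $z_k^{-1}$ is then an injective holomorphic map $\iota:Q\to\Sigma$. The functions $z_i\circ\iota$ omit $0$, $1$ and $\infty$, so they form normal families.

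Choose $\rho<\rho_1<\rho_2$ so that the annulus $\rho_1\le|\zeta|\le\rho_2$ misses $P$. Cover it by finitely many open discs $Q$ whose closed doubles miss $P$. A \emph{chart} is a branch $\iota:2Q\to\Sigma$ of some $z_k^{-1}$ such that $\iota(\overline Q)$ meets the set $\{\max_i|z_i|\le\rho_2\}$. There are boundedly many charts, and we may label them independently of $\nu$. On a chart each $z_i\circ\iota$ is bounded at some point of $\overline Q$. So we may assume that it converges locally uniformly on $2Q$ to a holomorphic function $\zeta_i$. Here $\zeta_k$ is the identity.

\emph{Step 2: on each chart, a scalar multiple of $(F-b)\circ\iota$ converges to a function which is not identically zero.} Let $I$ be the set of those $i$ for which $\zeta_i$ is constant. Then $k\notin I$. Let $j$ be the largest index outside $I$, and write $F-b=F_1+F_2$ with
\[ F_1:=\sum_{i\notin I}c_ig_i(z_i),\qquad F_2:=\sum_{i\in I}c_ig_i(z_i)-b. \]
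We have $c_j^{-1}F_1\circ\iota\to e^{\zeta_j}$. If $I$ is empty, then $F_2$ is constant, and we put $v=1$. Otherwise, fix $\rho_3>\max_{i\in I}|\zeta_i|$. By induction there is a $v$ such that $F_2$ is $v$-valent on
\[ G_I:=\{p\in\Sigma:\max_{i\in I}|z_i(p)|<\rho_3\}. \]
For large $\nu$, the chart maps any given compact subset of $2Q$ into $G_I$.

Put $\kappa:=c_j+\max_{\overline Q}|F_2\circ\iota|$. By Lemma \ref{montel}, we may assume that $\kappa^{-1}F_2\circ\iota\to H$ on $2Q$ and that $c_j/\kappa\to\gamma$, where $\gamma+\max_{\overline Q}|H|=1$. Then
\[ \kappa^{-1}(F-b)\circ\iota\to\gamma e^{\zeta_j}+H. \]
Suppose that this limit vanishes identically. Then $\gamma>0$, and $c_j^{-1}F_2\circ\iota\to-e^{\zeta_j}$.

Since $\zeta_j$ is an open map, there is a $q\in Q$ such that the vertical line through $\zeta_j(q)$ misses $P$. Let $Q^*$ be a thin rectangle centered at $\zeta_j(q)$, of height $2\pi(v+2)$, whose closure misses $P$. Let $\iota^*:Q^*\to\Sigma$ be the branch of $z_j^{-1}$ whose image contains $\iota(q)$. On a fixed small neighborhood of $q$ we have $\iota=\iota^*\circ z_j\circ\iota$. By Hurwitz's theorem, the image of this neighborhood under $z_j\circ\iota$ contains a fixed disc about $\zeta_j(q)$. Uniformly on that disc,
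\begin{equation}\label{two limits}
z_i\circ\iota^*\to\zeta_i\quad(i\in I),\qquad c_j^{-1}F_2\circ\iota^*(\zeta)\to-e^\zeta.
\end{equation}
By normality and the identity theorem, the convergence to the constants $\zeta_i$ holds locally uniformly on all of $Q^*$. Hence $F_2\circ\iota^*$ is eventually constant or $v$-valent on each compact subset of $Q^*$. By Lemma \ref{montel}, the second limit in \eqref{two limits} also holds on all of $Q^*$. Hurwitz's theorem now shows that $e^\zeta$ is $v$-valent on $Q^*$, which is false for a rectangle of this height. This completes Step 2.

\emph{Step 3: counting zeros.} The limits from Step 2 have only finitely many zeros in the closed discs $\overline Q$. Choose $\rho'\in(\rho_1,\rho_2)$ so that the circle $|\zeta|=\rho'$ avoids all of them. The boundary of $G(\rho')$ is piecewise real analytic, and it is covered by the images of the arcs $\overline Q\cap\{|\zeta|=\rho'\}$ under the charts. For large $\nu$, the functions $(F-b)\circ\iota$ have no zeros on these arcs, and their logarithmic derivatives there are bounded uniformly in $\nu$. Every component of $G(\rho')$ has non-empty boundary, since $z_1$ has a pole. By the argument principle, $F-b$ has boundedly many zeros in $G(\rho')\supset G(\rho)$. This is the desired contradiction.
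\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
Suppose that for each $\nu$ there is a counterexample with $l=\nu$ and $\eta=1/\nu$. After passing to a subsequence and discarding the $z_i$ that vanish identically, we may assume that all the $z_i$ are non-constant. Replace $g_i$ by
\[ e^z+\sum_{k=1}^\nu\big(g_i^{(k)}(0)-1\big)\frac{z^k}{k!}. \]
This does not change the derivatives of orders $1,\dots,\nu$ at $0$, and the new functions tend to $e^z$ locally uniformly. The resulting sum $F$ takes the value $F(p)$ with multiplicity greater than $\nu$ at $p\in G(1)$. This contradicts Lemma \ref{valency}.
\end{proof}

\section{The Proof of Theorem \ref{Main}(b) and (c)}\label{sec:det}
In both cases we verify the hypothesis of Corollary \ref{criterion}. Fix $0<\delta<1$, and call $U\subset\{1,\dots,R\}$ \emph{spread} if distinct elements of $U\cup\{0\}$ differ by at least $\delta R$. All but $O_m(\delta R^m)$ of the $m$-element sets are spread. Since $\delta$ is arbitrary, it suffices to prove that $s$ is injective on the spread $m$-element sets after $o(R^m)$ of them are discarded. From now on $\delta$, $m$ and the sequence are fixed, and $R$ is large.

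\begin{proof}[Proof of Theorem \ref{Main}(b)]
For $\delta R\le n\le R$ the hypothesis gives
\[ \frac{a_{n+1}}{a_n}\ge\exp\Big(\frac{2\log R}{\delta R}\Big)\ge1+\frac1R. \]
Let $u_1>\dots>u_m$ and $v_1>\dots>v_m$ list two different spread sets $U$ and $V$. Let $i$ be the first index at which they differ, say with $u_i>v_i$. Then $a_{u_i}-a_{v_i}\ge a_{v_i}/R$, whereas $a_{v_k}\le a_{v_i}/R^2$ for $k>i$. Hence $s(U)>s(V)$ once $R>m$.
\end{proof}

\subsection{Reduction of (c) to a Counting Problem}
Every element of a Hardy field has a finite or infinite limit at $+\infty$. We may enlarge the field so that it contains $x$ and $\log x$; see \cite{Bo}. Put
\[ D(x):=xa'(x)/a(x). \]
L'H\^opital's rule and the growth hypothesis give $D\to\infty$. If $D(x)/\log x\to\infty$, then $\lfloor a(n)\rfloor$ satisfies the hypothesis of (b), because $1/a(n)=o(1/n)$. So we may assume that $D(x)=O(\log x)$.

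L'H\^opital's rule now gives $xD'/D\to0$, so $D(x)\approx D(R)$ on $[\delta R,R]$. The function $w:=a/a'=x/D$ is $o(x)$, and hence $w'=1-aa''/(a')^2\to0$. In other words, $a''/a'\sim a'/a$. The same reasoning applies to $a'$, and by induction
\begin{equation}\label{derivatives}
\frac{a^{(k+1)}}{a^{(k)}}\sim\frac1w,\qquad a^{(k)}\sim\frac a{w^k}\qquad\text{for each fixed }k\ge0.
\end{equation}
For $x,y\in[\delta R,R]$ and fixed $k$, we therefore have, uniformly,
\begin{equation}\label{sizes}
\begin{gathered}
w(x)\approx w(y),\qquad w(x)\le R,\qquad a^{(k)}(x)\lesssim a(R)\Big(\frac{\log R}R\Big)^k,\\
a(R)\le R^{O(1)}a(\delta R),\qquad a(y)/a(x)\to\infty\quad\text{if }y\ge x+\delta R.
\end{gathered}
\end{equation}

Set
\[ \mathcal D:=\{(t,x_1,\dots,x_m)\in[\delta R,R]^{m+1}:x_1\ge t+1,\ x_{i+1}\ge x_i+\delta R\}, \]
\[ F(t,x_1,\dots,x_m):=a(x_1)+\dots+a(x_m)-a(t). \]

\begin{proposition}\label{count}
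Fix $m\ge1$ and $C>0$. Uniformly in $c\in\R$, the coordinate $t$ takes $O(R^{3/4})$ different values on the integer points of $\mathcal D$ at which $|F-c|\le C$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}(c), given Proposition \ref{count}]
Whenever two different spread $m$-element sets have the same sum, discard the one that contains the least element of their symmetric difference. Then $s$ is injective on the sets that remain.

Suppose that $U$ is discarded because of $V$, and let $t\in U$ be the least element of the symmetric difference. There are $O(R^{m-1})$ possibilities for $U\setminus\{t\}$ together with its subset $U\cap V$. Fix one. The set $V\setminus U$ is non-empty and spread, its elements exceed $t$, and
\[ \Big|\sum_{x\in V\setminus U}a(x)-a(t)-c\Big|\le2m,\qquad c:=\sum_{n\in U\setminus(V\cup\{t\})}a(n). \]
Proposition \ref{count}, with $|V\setminus U|$ in place of $m$, leaves $O(R^{3/4})$ possibilities for $t$. So only $O(R^{m-1/4})$ sets are discarded.
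\end{proof}

\subsection{Oscillation Along Curves}
We first show that $F$ cannot be almost constant along two kinds of curves.

\begin{lemma}\label{curves}
For all $q,\lambda_0\ge1$ there is a $\lambda$ such that, for large $R$, the oscillation of $F$ exceeds $a(R)R^{-\lambda}$ on each of the following subsets of $\mathcal D$:
\begin{itemize}
\item[(i)] an arc of complexity at most $q$ on which $t$ is constant, and which is a graph over an interval of length $R^{-\lambda_0}$ in one of the coordinates $x_k$;
\item[(ii)] a line segment whose projection to the $t$-axis has length $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Taylor's formula shows that a function $\psi$ on an interval of length at least $h$ satisfies
\[ |\psi^{(j)}|\lesssim_l h^{-j}\operatorname{osc}\psi+h^{l+1-j}\sup|\psi^{(l+1)}|,\qquad1\le j\le l. \]
We take $h$ to be a large negative power of $R$ and use \eqref{sizes}. It follows that, given $l$, $K$ and $K'$, there is a $\lambda$ such that on any interval of length at least $R^{-K}$,
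\begin{equation}\label{interp}
\begin{gathered}
|\psi^{(l+1)}|\le a(R)R^K\quad\text{and}\quad\operatorname{osc}\psi\le a(R)R^{-\lambda}\\
\text{imply}\quad|\psi^{(j)}|\le a(\delta R)R^{-K'}\quad\text{for }1\le j\le l.
\end{gathered}
\end{equation}

(i) Parametrize the arc by $y=x_k$, and put $\psi(y):=\sum_ia(x_i(y))$. At any point $y_0$ where the functions $x_i(y)$ are analytic, their germs generate a finite extension of $\C(y)$. This is the function field of a compact Riemann surface $\Sigma$, and the germs determine a point $p\in\Sigma$ at which $y-y_0$ is a local coordinate. The functions $x_i(y)$ satisfy polynomial equations of bounded degree. So their degrees on $\Sigma$, and by the Riemann--Hurwitz formula the genus of $\Sigma$, are at most some $\Delta=\Delta(m,q)$. Let $l$ and $\eta$ be given by Proposition \ref{zero}.

On some subinterval of length $\gtrsim_{q}R^{-\lambda_0}$, all the $x_i$ are analytic and their derivatives of order at most $l+1$ are monotone. The mean value theorem, applied on successively smaller concentric intervals, gives
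\[ |x_i^{(j)}|\lesssim_q R^{1+j\lambda_0},\qquad j\le l+1, \]
on an interval whose length is still $\gtrsim_qR^{-\lambda_0}$. By \eqref{sizes}, we have $|\psi^{(l+1)}|\le a(R)R^K$ there, for some $K=K(q,\lambda_0)>\lambda_0$. Choose $\lambda$ from \eqref{interp} with $K'=l+1$, and suppose that $\operatorname{osc}\psi\le a(R)R^{-\lambda}$.

Let $y_0$ be the midpoint of this interval, and put
\[ \xi_i:=x_i(y_0),\qquad c_i:=a(\xi_i),\qquad z_i:=\frac{x_i-\xi_i}{w(\xi_i)}. \]
Let $g_i$ be the Taylor polynomial of degree $l$ of $z\mapsto a(\xi_i+w(\xi_i)z)/c_i$ at $0$. By \eqref{derivatives} and \eqref{sizes}, we have $g_i^{(j)}(0)=1+o(1)$ for $j\le l$, and $c_i/c_{i+1}=o(1)$. Also,
\[ \sum_ic_ig_i(z_i)=\psi(y)+O(|y-y_0|^{l+1})\qquad\text{as }y\to y_0. \]
Now subtract from $g_k$ the polynomial
\[ \sum_{j=1}^l\frac{\psi^{(j)}(y_0)\,w(\xi_k)^j}{c_k}\,\frac{z^j}{j!}, \]
whose coefficients are $O(1/R)$ by \eqref{interp}. Since $w(\xi_k)z_k=y-y_0$, the sum $\sum_ic_i(g_i(z_i)-g_i(0))$ then vanishes at $p$ to order greater than $l$. For large $R$ this contradicts Proposition \ref{zero}.

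(ii) Parametrize the segment by $t$. Let $\alpha_i$ be the slope of $x_i$, so that $|\alpha_i|\le R$, and let $\psi$ be the restriction of $F$. Then $|\psi^{(7)}|\le a(R)R$ by \eqref{sizes}. Choose $\lambda$ from \eqref{interp} with $l=6$, $K=1$ and $K'=8$, and suppose that $\operatorname{osc}\psi\le a(R)R^{-\lambda}$. At any point of the segment, division by $a^{(j)}(t)\gtrsim a(\delta R)R^{-6}$ gives
\begin{equation}\label{even}
\sum_{i=1}^m\tau_{i,j}=1+O(R^{-2}),\qquad\tau_{i,j}:=\alpha_i^j\,\frac{a^{(j)}(x_i)}{a^{(j)}(t)}\ge0,\qquad j=2,4,6.
\end{equation}
By \eqref{derivatives} and \eqref{sizes}, $\tau_{i,j}\approx\alpha_i^ja(x_i)/a(t)$. For $i\ge2$ we have $a(x_i)/a(t)\to\infty$, so the case $j=2$ forces $\alpha_i=o(1)$. Put $\theta:=\sum_{i\ge2}\tau_{i,2}\le2$. Then \eqref{even} becomes
\begin{equation}\label{tau}
\tau_{1,2}=1-\theta+O(R^{-2}),\qquad\tau_{1,j}=1+o(1)\theta+O(R^{-2})\quad(j=4,6).
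\end{equation}
In particular, $\alpha_1\ne0$. Let $h:=\log(a(x_1)/a(t))$. Since $x_1\ge t+1$ and $w\le R$, we have $h\ge1/R$. Integrating the first relation in \eqref{derivatives} from $t$ to $x_1$ gives
\begin{equation}\label{logs}
\log\tau_{1,j}=j\log|\alpha_1|+(1+o(1))h.
\end{equation}
Consequently
\[ (1+o(1))h=3\log\tau_{1,4}-2\log\tau_{1,6}=o(1)\theta+O(R^{-2}). \]
As $h\ge1/R$, it follows that $\theta>0$, and that both $h$ and $R^{-2}$ are $o(\theta)$. The case $j=4$ of \eqref{logs} gives $\log|\alpha_1|=o(\theta)$. The case $j=2$ then gives $\tau_{1,2}=1+o(\theta)$, which contradicts \eqref{tau}.

The larger of the two values of $\lambda$ works in both cases.
\end{proof}

\subsection{The Determinant Method}
The next lemma is the basic step of \cite{BP,PW}, stated for points close to a set, as in \cite{H}. We include the proof because it is essential that $\lambda_0$ does not depend on the complexity.

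\begin{lemma}\label{det}
For every integer $e\ge2$ and every $\epsilon>0$ there is a $\lambda_0=\lambda_0(e,\epsilon)\geq 1$ with the following property. Let $Y\subset[0,R]^e$ be compact, of complexity at most $q$ and of dimension less than $e$. Then the integer points within distance $R^{-\lambda_0}$ of $Y$ lie on $O_{e,\epsilon,q}(R^\epsilon)$ algebraic hypersurfaces of degree $O_{e,\epsilon}(1)$.
\end{lemma}

\begin{proof}
Consider the $M=h^e$ monomials $x^\beta$ of degree less than $h$ in each variable, and let $b:=\lfloor(M/2)^{1/(e-1)}\rfloor$. Since $b/h\to\infty$ with $h$, we can fix $h$ so that $\epsilon b>2e^2h$. Put $\lambda_0:=ehM+1$.

Apply Proposition \ref{YG} to $R^{-1}Y$ with $d=e-1$. Cut the domain of each map $\varphi$ into $O(R^\epsilon)$ cubes of side at most $\rho:=R^{-\epsilon/e}$. Let $y_1,\dots,y_M$ lie in one cube. By Taylor's formula, the $M\times M$ matrix $(\varphi(y_i)^\beta)$ differs by $O(\rho^b)$ from a matrix of rank at most $b^{e-1}\le M/2$. Its entries are bounded, so its determinant is $O(\rho^{bM/2})$.

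If $n_i$ is an integer point within distance $R^{-\lambda_0}$ of $R\varphi(y_i)$, it follows that
\[ \det\big((n_i/R)^\beta\big)=O\big(\rho^{bM/2}+R^{-\lambda_0}\big)=o(R^{-ehM}). \]
Thus the integer $\det(n_i^\beta)$ vanishes for large $R$. This holds for any $M$ integer points associated with the cube. Hence some non-trivial linear combination of the monomials vanishes at all of those points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Call the integer points in question \emph{solutions}. Fix a small $\epsilon>0$, and cut $[\delta R,R]^{m+1}$ into $O(R^{(m+1)\epsilon})$ cubes of side at most $R^{1-\epsilon}$. For any fixed $\lambda$, Taylor's formula and \eqref{sizes} give on each cube $Q$ a polynomial $P$ of degree $O_{\epsilon,\lambda}(1)$ with $|F-P|\le a(R)R^{-\lambda-1}$. The set
\[ V_\lambda:=\{x\in Q\cap\mathcal D:|P(x)-c|\le2a(R)R^{-\lambda-1}\} \]
has complexity $O_{\epsilon,\lambda}(1)$. It contains all the solutions in $Q$ for large $R$, because $a$ grows faster than every polynomial. The oscillation of $F$ on $V_\lambda$ is at most $6a(R)R^{-\lambda-1}<a(R)R^{-\lambda}$.

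\emph{Lowering the dimension.} Let $Z\subset\mathcal D$ have complexity at most $q$ and dimension $e\ge2$. We claim that the solutions in $Z$ lie in $O_{\epsilon,q}(R^{(m+2)\epsilon})$ subsets of $Z$ of dimension less than $e$ and complexity $O_{\epsilon,q}(1)$.

After intersecting with a cube and decomposing, we may assume that $Z\subset Q$ is a cell of dimension $e$ and complexity $O_q(1)$, with $t$ as the first coordinate. Let $\pi:Z\to\R^e$ be the projection onto its free coordinates. Since $e\ge2$, the last free coordinate is some $x_k$. A segment of $\pi(Z)$ in this direction lifts to an arc on which $t$ is constant, of complexity at most some $q'=O_q(1)$.

Take $\lambda_0$ from Lemma \ref{det}, and then take $\lambda$ from Lemma \ref{curves} for $q'$ and $\lambda_0$. By part (i) of that lemma, $\pi(Z\cap V_\lambda)$ contains no segment of length $R^{-\lambda_0}$ in the $x_k$ direction. Each of its points is therefore within $R^{-\lambda_0}$ of its boundary, which has dimension less than $e$ and complexity $O_{\epsilon,q}(1)$. By Lemma \ref{det}, the projections of the solutions in $Z$ lie on $O_{\epsilon,q}(R^\epsilon)$ hypersurfaces of bounded degree. Their preimages in $Z$ have dimension less than $e$, which proves the claim.

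\emph{Curves.} Start from $Z=\mathcal D$ and apply the claim at most $m$ times. After a further decomposition, the solutions lie in $O_\epsilon(R^{O_m(\epsilon)})$ cells of dimension at most one and complexity $O_\epsilon(1)$, each contained in a cube $Q$. A cell on which $t$ is constant contributes one value of $t$. Any other cell is a graph $t\mapsto(x_1(t),\dots,x_m(t))$. After a bounded subdivision, each $x_i''$ is positive, negative or identically zero.

If some $x_i''$ does not vanish, Jarn\'ik's theorem in the $(t,x_i)$-plane shows that the cell contains $O(R^{2/3})$ solutions. Otherwise the cell is a line segment. With $\lambda$ as in Lemma \ref{curves}(ii), it meets $V_\lambda$ in $O_\epsilon(1)$ intervals, each of whose projections to the $t$-axis has length at most $1$. So it contains $O_\epsilon(1)$ solutions.

In total, $t$ takes $O_\epsilon(R^{2/3+O_m(\epsilon)})$ values. Choosing $\epsilon$ small proves the proposition, and Theorem \ref{Main} follows.
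\end{proof}

\end{document}
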